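\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\bG{\mathbf G}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cO{\mathcal O}
\def\fp{\mathfrak p}
\def\bt{\mathbf t}
\def\Many{\mathsf Q}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
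\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\title{Being a higher rank lattice of non-zero Euler characteristic is a first order property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a single first order sentence whose finitely generated models are exactly the irreducible lattices, uniform or not, in the connected centerless higher rank Lie groups that have a compact Cartan subgroup.
\end{abstract}

\section{Introduction}

Avni and Meiri asked whether the first order language of groups can recognize higher rank arithmetic groups, and conjectured that it can.

\begin{conjecture}[{\cite[Conjecture 1.1]{AM20}}]\label{conj}
Among finitely generated groups, the higher rank arithmetic groups are the models of one first order sentence.
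\end{conjecture}

They found such a sentence for the family $\PSL_d(O)$, with $d\ge3$ and $O$ a ring of $S$-integers, and announced an extension to a larger family. Here we find one for the lattices of non-zero Euler characteristic, including all the uniform ones.

Let $\cC$ be the class of groups isomorphic to an irreducible lattice in a connected semisimple Lie group which has trivial center, no compact factors, real rank at least two, and a compact Cartan subgroup. The last condition is equivalent to the non-vanishing of the Euler characteristic of the lattice \cite{Har}. The simple factors that may occur, in any number, are those locally isomorphic to $\SU(p,q)$, $\Sp_{2n}(\R)$, $\Sp(p,q)$, $\SO^*(2n)$, $\SO(p,q)$ with $pq$ even, $E_{6(2)}$, $E_{6(-14)}$, or a non-compact real form of $G_2$, $F_4$, $E_7$ or $E_8$. In particular, $\cC$ contains every irreducible higher rank lattice of Hermitian type. Our main result is:

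\begin{theorem}\label{thm:main}
If $(\Gamma_n)_n$ is an enumeration of $\cC$ up to isomorphism, then the sequence $(\Gamma_n)_n$ is bi-interpretable with $\Z$.
\end{theorem}

Thus one set of formulas works for all ranks, all fields of definition and all subgroups of finite index. This uniformity gives

\begin{corollary}\label{cor:sentence}
There is a sentence $\varphi$ in the language of groups such that a finitely generated group satisfies $\varphi$ if and only if it belongs to $\cC$.
\end{corollary}

Another consequence is

\begin{corollary}\label{cor:more}
Each of the following subclasses of $\cC$ is the class of finitely generated models of a sentence: the uniform lattices, the lattices of Hermitian type, the lattices in a given Lie group, and the isomorphism class of a given group. Moreover, one formula defines, as its parameters vary, every finitely generated subgroup of every group in $\cC$.
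\end{corollary}

The closest earlier work concerns one lattice at a time. Avni, Lubotzky and Meiri \cite{ALM} proved that non-uniform higher rank lattices are first order rigid. Avni and Meiri \cite{AM} proved bi-interpretability with $\Z$ for centerless non-uniform lattices and for a class of uniform lattices of orthogonal type in dimension at least $9$; see also \cite{AM23}. For Chevalley groups, see \cite{ST,BG}. These papers rely on unipotent elements or on bounded products of conjugacy classes, and they treat groups for which the congruence subgroup problem is solved. The class $\cC$ contains lattices, such as those coming from quaternion division algebras, for which that problem is listed as open in \cite{Rap}.

We follow the general plan of \cite{AM,AM20}: define the congruence subgroups, then the integers, and then an enumeration of the group. The way we carry it out is different. A formula can say that the centralizer of $x$ has rank one, by counting cosets of squares (a standard device; see, e.g., \cite{Per}). By Dirichlet's unit theorem, this is a statement about the eigenvalues of $x$, so it is invariant under the commensurator of the lattice. We show that a fixed finite list of such tests, with variables ranging over a cyclic group, separates the elements of the lattice. It follows that conjugation by suitable elements of the commensurator is definable, and the domains of these partial automorphisms lead to the congruence subgroups. Most of the work goes into making the tests independent of the dimension.

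We do not treat Lie groups without a compact Cartan subgroup, nor $S$-arithmetic groups with non-archimedean factors. So Conjecture \ref{conj} in its full generality is not settled here.

\section{Model theory preliminaries}

\begin{definition}
A family of sets, each contained in a power of some group, is \emph{uniformly definable} if one formula defines all of them. The parameters may depend on the set. A sequence of groups is \emph{bi-interpretable with $\Z$} if each group and the ring $\Z$ interpret one another so that the two interpretations, and the isomorphisms given by their two compositions, are uniformly definable \cite[\S2]{AM20}.
\end{definition}

A \emph{code} is an integer $e$ that encodes a number field $K$, a Lie algebra $\mathfrak g$ over $K$ with a basis, and a finite tuple in $\Aut(\mathfrak g)$. Let $\Gamma_e$ be the group generated by this tuple, and let $\gamma_{e,n}$, $n\in\N$, be the value of the $n$-th word in the generators. Equality and multiplication of these elements are computable from $e$ and the indices. So the groups $\Gamma_e$ are interpreted in $\Z$ by fixed formulas with parameter $e$.

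The second part of the next lemma is a version of an argument of Khelif \cite{Kh}; see also \cite{Nie} and \cite[Corollary 1.3]{AM20}.

\begin{lemma}\label{lem:logic}
Let $E$ be a set of codes of infinite groups. Suppose that, uniformly in $e\in E$, one can define in $\Gamma_e$ an infinite cyclic subgroup $\langle a\rangle$, the operation $(a^i,a^j)\mapsto a^{ij}$, and the relation $\{(\gamma_{e,n},a^n)\mid n\in\N\}$.
\begin{enumerate}
\item The sequence $(\Gamma_e)_{e\in E}$ is bi-interpretable with $\Z$.
\item If $E$ is definable in $\Z$, then there is a sentence whose finitely generated models are, up to isomorphism, the groups $\Gamma_e$, $e\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) One composite isomorphism is the given relation. The other sends $i$ to the indices of $a^i$, and is computable from $e$ and an index of $a$.

(2) For $n,k\ge0$, let $B(n,k)\subseteq\Gamma_e$ be the finite set of products of at most $2^k$ of the elements $\gamma_{e,0},\dots,\gamma_{e,n}$. By (1), this family is given by a fixed formula. Consider the sentence saying of a group $\Delta$ that, for some choice of parameters, the following hold.
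\begin{itemize}
\item[(a)] The formulas for $\langle a\rangle$ define a discretely ordered ring $R$.
\item[(b)] Some $e\in R$ satisfies the formula for $E$, and the formula for the given relation defines an isomorphism between $\Delta$ and the group that the formulas for $\Gamma_e$ interpret in $R$.
\item[(c)] For $n,k\in R_{\ge0}$, the sets $B(n,k)$ are proper subsets of $\Delta$, increase with $n$ and $k$, and satisfy $B(n,k)B(n,k)\subseteq B(n,k+1)$ and $\bigcup_nB(n,0)=\Delta$.
\end{itemize}
It holds in $\Gamma_e$ for every $e\in E$. Let $\Delta$ be a finitely generated model. Some $B(n,0)$ contains a symmetric generating set, so $\Delta=\bigcup_{k\in\N}B(n,k)$. By (c), no element of $R$ exceeds all the standard integers. Hence $R\cong\Z$, and (b) applies.
\end{proof}

\section{Notation}

\begin{enumerate}
\item By Margulis's arithmeticity theorem \cite[Chapter IX]{Mar}, the members of $\cC$ are the following groups $\Gamma$. The field $K$ is totally real, with ring of integers $O$. The group $\bG\subseteq\GL(\mathfrak g)=\GL_d$ is a connected, adjoint, absolutely simple $K$-group. The Lie group $G=\bG(K\otimes\R)=\prod_{v\mid\infty}\bG(K_v)$ has real rank at least two and has a compact Cartan subgroup. Finally, $\Gamma\subseteq\bG(K)\cap G^\circ$ is \emph{arithmetic}, meaning that it is a subgroup of $\bG(K)$ commensurable with $\bG(O)$. We write $\Res$ for restriction of scalars from $K$ to $\Q$.

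\item Let $\Lambda$ be arithmetic. Consider the $x\in\Lambda$ for which $C=\Cent_\Lambda(x)$ is abelian and has no element of order two. We put such an $x$ in $X^+(\Lambda)$ if $[C:C^2]=2$, and in $X^-(\Lambda)$ if $[C:C^2]>2$. These sets are defined by fixed formulas. As $C$ is finitely generated, its rank is one in the first case and at least two in the second. Two elements, possibly of different arithmetic groups, are \emph{opposite} if one lies in $X^+$ and the other in $X^-$. Since any two arithmetic groups $\Lambda,\Lambda'$ are commensurable, an element of $\Lambda\cap\Lambda'$ is never opposite to itself.

\item Fix a real place $v_0$ with $\bG(K_{v_0})$ non-compact. A Cayley transform of a compact Cartan subgroup \cite[\S VI.7]{Kn} gives a maximal $K_{v_0}$-torus of real rank one with a real root $\alpha$. A maximal $K$-torus $T$ is \emph{admissible} if it is conjugate to this torus at $v_0$, it is compact at the other real places, and the image of the Galois group in $\Aut X^*(T)$ contains the Weyl group $W$.

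\item Fix an admissible $T$. Let $\nu=\alpha^\vee:\R^\times\to G$. The root $\alpha$ gives a homomorphism $\SL_2(\R)\to G^\circ$; let $w$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $L$ be the centralizer of $\nu$ in $G$, and let $U$ and $U^-$ be the unipotent groups expanded and contracted by $\nu(r)$, $r>1$. The set $\cB=U^-LU$ is open and dense in $G$. Put $\lambda(u^-lu)=l$.

\item Let $M$ be the group of real points of the adjoint quotient of $L$, and let $m(x)\in M$ be the image of $\lambda(x)$. The image of $T$ is a compact connected maximal torus $T_M$ of $M$. The real rank of $M$ is one less than that of $G$, so $M$ is not compact.

\item In a reductive group, $\disc$ is the class function that equals $\prod_\beta(1-\beta)$, the product over all roots, on a maximal torus. An element $\mu\in M$ is \emph{regular} if $\disc(\mu)\ne0$, and \emph{elliptic} if, in addition, its centralizer is compact. Ellipticity is locally constant on the regular set.

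\item In each fundamental representation of the simply connected cover of $\bG$, choose weight vectors $\xi_\chi$ and dual weight vectors $\xi_\chi^*$ for the extremal weights $\chi$. An element $p$ is \emph{transverse} if all the numbers $\langle p\xi_\chi,\xi_{\chi'}^*\rangle$ are non-zero. Transverse elements form a dense $K$-open subset of $\bG$. They lie in the big cell of every Borel subgroup containing $T$. In particular, the transverse elements of $\bG(K)$ lie in $\cB$.
\end{enumerate}

We will use the following known results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item \textup{(Dirichlet; \cite[Theorem 5.12]{PlR})} If $T$ is a $K$-torus and $S$ is a finite set of places containing the archimedean ones, then $T(O_S)$ is finitely generated of rank $\sum_{v\in S}\rk_{K_v}T-\rk_KT$.
\item \textup{(Prasad--Rapinchuk \cite{PR01,PR03})} Given maximal tori of $\bG$ over finitely many completions of $K$, there is a maximal $K$-torus conjugate to each of them over the respective completion, whose Galois group contains $W$. In particular, admissible tori exist.
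\item \textup{(Evertse \cite{Ev}, van der Poorten--Schlickewei \cite{PS})} Let $u_n=\sum_{i=1}^kc_i\theta_i^n$, where $k\geq1$, the $c_i,\theta_i$ are non-zero algebraic numbers, and no $\theta_i/\theta_j$ with $i\neq j$ is a root of unity. For every $\epsilon>0$ and all large $n$, $|u_n|\ge e^{-\epsilon n}\max_i|\theta_i|^n$.
\item \textup{(Schinzel \cite{Sch})} Let $\theta$ be a unit of a number field which is not a root of unity. For every large $n$, there is a prime ideal modulo which $\theta$ has order exactly $n$.
\end{enumerate}
\end{theorem}

\section{Lemmas on arithmetic groups}

The goal of this section is Proposition \ref{prop:tests}. Throughout, $T$ is admissible.

\begin{lemma}\label{lem:torus}
The group $A_T=\{t^{12}\mid t\in\Gamma\cap T(K)\}$ is infinite cyclic and lies in $T(K\otimes\R)^\circ$. Every infinite subset of $A_T$ is Zariski dense in $\Res T$. If $1\ne a\in A_T$, then $\Cent_\Gamma(a)=\Gamma\cap T(K)$ and the positive powers of $m(a)$ are dense in $T_M$.
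\end{lemma}

\begin{proof}
The Galois group acts irreducibly and non-trivially on $X^*(T)\otimes\Q$. So $T$ is $K$-anisotropic, and $\Gamma\cap T(K)$ has rank one. If $t\in T(K)$ has finite order, then $\alpha(t)=\pm1$ because $\alpha$ is real. By Galois conjugation, $\alpha'(t)=\pm1$ for all $\alpha'\in W\alpha$. For every root $\beta$ there is such an $\alpha'$ not orthogonal to $\beta$, and then $\alpha'-s_\beta\alpha'$ is $\pm\beta$, $\pm2\beta$ or $\pm3\beta$. Hence $t^{12}=1$. Squares in a real torus lie in its identity component, so the first assertion follows.

Let $1\neq a\in A_T$, and let $T'$ be the identity component of the Zariski closure of $\langle a\rangle$ in $\Res T$. It has real rank one, so $(\Res T)/T'$ is $\R$-anisotropic. Its character group is therefore a Galois submodule of $X^*(\Res T)=\bigoplus_{v\mid\infty}X^*(T_v)$ on which complex conjugation acts as $-1$. Suppose it is non-zero. The Galois group permutes the summands transitively, so, by irreducibility, the submodule projects onto a subgroup of finite index in $X^*(T_{v_0})$. Complex conjugation preserves each summand, so it acts as $-1$ on $X^*(T_{v_0})$. This is absurd, since it fixes $\alpha$.

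Thus $\langle a\rangle$ is Zariski dense. By Theorem \ref{thm:known}(3), a non-zero regular function on $\Res T$ vanishes at only finitely many powers of $a$. The rest follows, since closed subgroups of $T_M$ are algebraic.
\end{proof}

Fix $1\ne a\in A_T$ and put $A=\langle a\rangle$. Replacing $\alpha$ by $-\alpha$ if necessary, we write $a=a_c\nu(r_0)$, where $r_0>1$ and $a_c$ lies in the maximal compact subgroup of $T(K\otimes\R)$. Everything below also applies to the pair $(a^{-1},-\alpha)$.

\begin{definition}
A sequence $(g_n)$ in $G$ has \emph{shape} $(x,y)$ if $g_n=x_n\nu(r_n)y_n$, where $x_n\to x$, $y_n\to y$ and $r_n\to+\infty$.
\end{definition}

\begin{lemma}\label{lem:shape}
Let $(g_n)$ and $(g_n')$ have shapes $(x,y)$ and $(x',y')$, and let $\Gamma'\subseteq\Gamma$ be a subgroup of finite index.
\begin{enumerate}
\item If $yx'\in\cB$, then $(g_ng_n')$ has shape $(x\lambda(yx'),y')$.
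\item $(g_n^{-1})$ has shape $(y^{-1}w,w^{-1}x^{-1})$.
\item If $x,y\in\cB$, then $g_n\in\cB$ for large $n$, and $m(g_n)\to m(x)m(y)$.
\item Every pair in $G^\circ\times G^\circ$ is the shape of a sequence in $\Gamma'$.
\item If $\cO\subseteq M^\circ$ is open and non-empty, then $\{\gamma\in\Gamma'\cap\cB\mid m(\gamma)\in\cO\}$ is Zariski dense in $\bG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $y_nx_n'=u_n^-l_nu_n$. Then
\[
g_ng_n'=x_n\bigl(\nu(r_n)u_n^-\nu(r_n)^{-1}\bigr)l_n\cdot\nu(r_nr_n')\cdot\bigl(\nu(r_n')^{-1}u_n\nu(r_n')\bigr)y_n',
\]
and both conjugates tend to $1$.

(2) We have $\nu(r)^{-1}=w\nu(r)w^{-1}$.

(3) Write $x_n=u_n^-l_nu_n$ and $y_n=z_n^-l_n'z_n$. Then $g_n=u_n^-l_n\nu(r_n)q_nl_n'z_n$, where $q_n=\nu(r_n)^{-1}u_n\nu(r_n)z_n^-$ tends to an element of $U^-$. So $\lambda(g_n)=l_n\nu(r_n)\lambda(q_n)l_n'$ and $\lambda(q_n)\to1$.

(4) By strong approximation, $\Gamma'\bG(K_{v_0})^\circ$ is dense in $G^\circ$. By the Howe--Moore theorem \cite{HM}, the flow $\nu(r)$, $r>0$, is mixing on $\Gamma'\backslash G^\circ$. So for neighborhoods $\cO_x$ of $x$ and $\cO_y$ of $y$, the set $\cO_x\nu(r)\cO_y$ meets $\Gamma'$ for all large $r$.

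(5) Let $f\ne0$ be a regular function on $\bG$, evaluated at $v_0$. Write $f(x\nu(r)y)=\sum_{j\le k}f_j(x,y)r^j$ with $f_k\ne0$. The pairs $(x,y)\in(G^\circ\cap\cB)^2$ with $m(x)m(y)\in\cO$ form a non-empty open set, so one of them has $f_k(x,y)\ne0$. Apply (4) and (3) to it.
\end{proof}

The next lemma holds for any cocharacter $\nu$ of a real or complex reductive group, with $L,U,U^-,\lambda$ defined as above.

\begin{lemma}\label{lem:conj}
For $x$ in a compact subset of $U^-LU$ and $r\to+\infty$, we can write $x\nu(r)=\kappa\, l\nu(r)\kappa^{-1}$, where $\kappa$ is bounded, $l\in L$, and $l=\lambda(x)+O(1/r)$. For large $r$, the centralizer of $l\nu(r)$ is contained in $L$.
\end{lemma}

\begin{proof}
Let $\mathfrak u,\mathfrak u^-$ be the Lie algebras of $U,U^-$. Let $E$ be the restriction of $\Ad\nu(r)^{-1}$ to $\mathfrak u$, and $E^-$ the restriction of $\Ad\nu(r)$ to $\mathfrak u^-$. Both are $O(1/r)$. We look for $\kappa=\exp(\zeta)\exp(-E\eta)$, with $\zeta\in\mathfrak u^-$ and $\eta\in\mathfrak u$. The equation becomes
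\[
x=\exp(\zeta)\exp(-E\eta)\,l\,\exp(\eta)\exp(-E^-\zeta).
\]
For $E=E^-=0$, the right side is a diffeomorphism onto $U^-LU$ in the variables $(\zeta,l,\eta)$. So the implicit function theorem applies.

The eigenvalues of $\Ad(l\nu(r))$ are large on $\mathfrak u$, small on $\mathfrak u^-$, and of moderate size on the Lie algebra of $L$. An element commuting with $l\nu(r)$ therefore normalizes $LU$ and $LU^-$, so it lies in $L$.
\end{proof}

\begin{lemma}\label{lem:transverse}
\begin{enumerate}
\item If $y$ is transverse and $x$ is arbitrary, then $ytx$ and $xty$ are transverse for all $t$ in a Zariski dense open subset of $T$.
\item Let $\Phi\ne0$ be a regular class function on a connected semisimple group, and let $p$ lie in the big cell of a Borel subgroup with a given maximal torus. Then $t\mapsto\Phi(pt)$ is not identically zero on that torus.
\item A transverse element commutes with no non-trivial element of $T$.
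\end{enumerate}
\end{lemma}

\begin{proof}
(1) For an extremal weight $\psi$, the coefficient of $\psi(t)$ in $\langle ytx\xi_\chi,\xi^*_{\chi'}\rangle$ is $\langle x\xi_\chi,\xi_\psi^*\rangle\langle y\xi_\psi,\xi_{\chi'}^*\rangle$. By the Bruhat decomposition, this is non-zero for some $\psi$. The case of $xty$ is symmetric.

(2) Expand $\Phi$ in irreducible characters, and let $\chi$ be maximal among the highest weights that occur. The coefficient of $\chi(t)$ in $\Phi(pt)$ is a non-zero multiple of $\langle p\xi_\chi,\xi_\chi^*\rangle\neq 0$.

(3) An element of $T$ commuting with a transverse element is killed by all differences of extremal weights of a fundamental representation. These differences include the simple roots.
\end{proof}

For transverse $p\in\bG(K)$, let $\Omega^+(p)$ be the set of $\tau\in T_M$ such that $m(p)\tau$ is elliptic. Let $\Omega^-(p)$ be the set of $\tau$ such that $m(p)\tau$ is regular and not elliptic. These sets are open, and their union is dense by Lemma \ref{lem:transverse}(2). They govern the ranks of centralizers along the coset $pA$.

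\begin{lemma}\label{lem:types}
Let $\Lambda$ be an arithmetic group containing $a$ and a transverse element $p$.
\begin{enumerate}
\item For all large $n$, if $pa^n\in X^\pm(\Lambda)$, then $m(a^n)\in\Omega^\pm(p)$.
\item If $\mathcal K\subseteq\Omega^\pm(p)$ is compact, then $pa^n\in X^\pm(\Lambda)$ for all large $n$ with $m(a^n)\in\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for large $n$, the centralizer $T_n$ of $pa^n$ in $\bG$ is a $K$-anisotropic torus. In a maximal torus of $\Res\bG$, consider the elements that are fixed by a non-trivial element of the Weyl group, or are killed by $2\chi$ for some non-zero sum $\chi$ of distinct roots. They form a proper closed invariant subset, so some class function $\Phi\ne0$ vanishes on it. By Lemmas \ref{lem:torus} and \ref{lem:transverse}(2), $\Phi(pa^n)\ne0$ for large $n$, and then $T_n$ is a torus. If $T_n$ had a non-trivial $K$-cocharacter, the sum of the roots that are positive on it would be a non-trivial $K$-character. Its value at $pa^n$ would be a unit of $K$, so would have norm $\pm1$. This contradicts $\Phi(pa^n)\ne0$.

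Thus $\Cent_\Lambda(pa^n)$ is abelian, and its rank is the real rank of $\Res T_n$. By Lemma \ref{lem:conj}, $pa^n=pa_c^n\nu(r_0^n)$ is conjugate, by a bounded element, to $l_n\nu(r_0^n)$, where
\[
m(l_n)=m(p)m(a^n)+O(r_0^{-n}),
\]
and the same element conjugates $T_n$ to $\Cent_L(l_n)$. The center of $L$ has real rank one. So $\Cent_\Lambda(pa^n)$ has rank one if $m(l_n)$ is elliptic, and rank at least two otherwise.

The function $\tau\mapsto\disc(m(p)\tau)$ is a non-zero combination of characters of $T_M$ with algebraic coefficients. The values of these characters at $m(a)$ are algebraic and of absolute value one. By Lemma \ref{lem:torus}, their ratios are not roots of unity. Theorem \ref{thm:known}(3) gives $|\disc(m(p)m(a^n))|\ge r_0^{-n/2}$ for large $n$. Hence $m(l_n)$ and $m(p)m(a^n)$ are joined by a short path of regular elements, and one is elliptic if and only if the other is. This proves (1).

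For (2), it remains to exclude elements of order two. Suppose that, for infinitely many $n$ with $m(a^n)\in\mathcal K$, there is $\zeta_n\in\Cent_\Lambda(pa^n)$ of order two. Along a subsequence, $l_n$ converges to a regular element $l$ of $L$. Then the torus $\Cent_L(l_n)$ is conjugate to the connected centralizer of $l$ by an element close to $1$. So the $\zeta_n$ are bounded. As $\Lambda$ is discrete, we may assume that they are all equal to some $\zeta$. By Lemma \ref{lem:torus}, $\zeta$ commutes with all of $pT$. So $\zeta\in T$ and $\zeta$ commutes with $p$, contrary to Lemma \ref{lem:transverse}(3).
\end{proof}

Next we extract an algebraic invariant from the wall between $\Omega^+(p)$ and $\Omega^-(p)$.

\begin{definition}
A \emph{frame} consists of an embedding $K\to\C$, a Borel subgroup of $\bG_\C$ containing $T$, and a simple root $\beta$. There are finitely many frames. Given a frame, let $\omega$ be the fundamental weight dual to $\beta^\vee$, and put $\xi_1=\xi_\omega$ and $\xi_2=\xi_{\omega-\beta}$. For transverse $p$, put
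\begin{gather*}
p_{ij}=\langle p\xi_j,\xi_i^*\rangle,\qquad \delta(p)=p_{11}p_{22}-p_{12}p_{21},\\
q_p(Y)=p_{11}^{-2}\bigl((p_{11}Y+p_{22})^2-4\delta(p)Y\bigr).
\end{gather*}
\end{definition}

The matrix $(p_{ij})$ is the image in $\PGL_2$ of the Levi component of $p$ for the minimal non-Borel parabolic subgroup attached to $\beta$. In particular $\delta(p)\neq0$. The roots of $q_p$ are the numbers $Y$ for which $(p_{ij})\cdot\mathrm{diag}(Y,1)$ has a repeated eigenvalue.

\begin{lemma}\label{lem:wall}
Let $\Lambda,\Lambda'$ be arithmetic groups containing $a$, and let $p\in\Lambda$ and $p'\in\Lambda'$ be transverse. Suppose that each of $X^+(\Lambda)$ and $X^-(\Lambda)$ contains $pa^n$ for infinitely many $n>0$, and that $pa^n$ and $p'a^n$ are never opposite. Then, for some frame, $q_p$ and $q_{p'}$ have a common root.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:types}(1), both $\Omega^+(p)$ and $\Omega^-(p)$ are non-empty. By Lemma \ref{lem:types}(2) and the density of the powers of $m(a)$, the set $\Omega^\pm(p)$ is disjoint from $\Omega^\mp(p')$.

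Write $M=\prod M_j$ and $T_M=\prod T_j$, where the $M_j$ are simple, and let $\mu_j,\mu_j'$ be the components of $m(p),m(p')$. The sets $\Omega^+(p)$ and $\Omega^+(p')$ are non-empty products of subsets of the $T_j$, and they agree wherever $m(p)\tau$ and $m(p')\tau$ are both regular. Hence there is a $j$ with the following two properties. First, $\mu_jT_j$ contains both elliptic elements and regular non-elliptic elements. Second, if $\tau\in T_j$ and both $\mu_j\tau$ and $\mu_j'\tau$ are regular, then both or neither are elliptic.

We claim that the Laurent polynomials $f(\tau)=\disc(\mu_j\tau)$ and $f'(\tau)=\disc(\mu_j'\tau)$ have a common factor $\phi$ which is not a monomial. Otherwise, their common zero set has real codimension at least two in $T_j$, so its complement is connected. At each point of this complement, one of $\mu_j\tau$, $\mu_j'\tau$ is regular. Recording whether it is elliptic gives a well defined, locally constant and non-constant function, a contradiction.

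Choose an edge of the Newton polytope of $\phi$. Choose a cocharacter $\eta$ of the complexification of $T_j$ whose maximum on the polytope is attained exactly on this edge, and which is orthogonal to no root that is not parallel to the edge. The leading coefficient of $\phi(\tau\eta(r))$ in $r$ is not a monomial in $\tau$, and it divides the leading coefficients of $f(\tau\eta(r))$ and $f'(\tau\eta(r))$.

Let $L_\eta$ be the centralizer of $\eta$, and let $\lambda_\eta(\mu_j)$ be the $L_\eta$-component of $\mu_j$, which exists by transversality. By Lemma \ref{lem:conj}, the leading coefficient of $f(\tau\eta(r))$ is a monomial times $\disc_{L_\eta}(\lambda_\eta(\mu_j)\tau)$, and likewise for $f'$. So $L_\eta$ is not a torus, and its roots form a single pair $\pm\beta$. At the place to which $M_j$ belongs, order the roots of $\bG$ first by $\nu$ and then by $\eta$, and complete this to a positive system containing $\beta$. Then $\beta$ is simple, and we obtain a frame. For this frame, the two leading coefficients are monomial multiples of $q_p(\beta(\tau))$ and $q_{p'}(\beta(\tau))$. The lemma follows.
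\end{proof}

Given a frame, let $\mathcal P$ be the maximal parabolic subgroup stabilizing the line $[\xi_1]$. Let $F$ be the non-constant rational function $\xi\mapsto\langle\xi,\xi_1^*\rangle/\langle\xi,\xi_2^*\rangle$ on $\bG/\mathcal P$.

\begin{definition}\label{def:generic}
A transverse element $y$ is \emph{generic} if the following hold for every frame.
\begin{enumerate}
\item The function $\xi\mapsto F(y\xi)$ has non-zero derivative at $[\xi_1]$ along each root subgroup not contained in $\mathcal P$.
\item The point $y[\xi_1]$ has trivial stabilizer in $T$ and is fixed by no root subgroup.
\end{enumerate}
\end{definition}

The generic elements contain a dense Zariski open set. For (2), this holds because $\bG$ acts faithfully on $\bG/\mathcal P$. If (1) failed along some root subgroup for all $y$, then $y\mapsto F(y\xi_1)$ would be right invariant under that subgroup and under $\mathcal P$. These generate $\bG$, so $F$ would be constant.

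Given $y,y_*$, and $\bt=(t_1,t_2,t_3)\in T^3$, put
\[
P(x;\bt)=y\,t_1\,x\,t_2\,y\,t_3\,y_*.
\]
If $y,y_*$ are transverse, then by Lemma \ref{lem:transverse}(1) so is $P(x;\bt)$, for all $\bt$ in a dense open set depending on $x$.

\begin{lemma}\label{lem:rigid}
Let $x,x',y,y_*\in\bG(K)$, with $y$ generic and $y_*$ transverse. Suppose that, for every $\bt$ in a Zariski dense subset of $T(K)^3$, there is a frame for which $q_{P(x;\bt)}$ and $q_{P(x';\bt)}$ have a common root. Then $x=x'$.
\end{lemma}

\begin{proof}
Since $T^3$ is irreducible, there is one frame for which the resultant of the two polynomials vanishes identically in $\bt$. Work over $\C$ with this frame. Take $t_1,t_2$ in general position, so that $\tilde x=xt_2y$ and $g=yt_1\tilde x$ are transverse, as are the corresponding elements $\tilde x'$ and $g'$. Regard $p=gt_3y_*$ and $p'=g't_3y_*$ as functions of $t_3$.

Order the weights by a dominant linear form in general position. The leading term of $p_{ij}$ is $g_{i1}(y_*)_{1j}\,\omega(t_3)$. The leading term of $\delta(p)$, which is a matrix coefficient of the exterior square, is $\delta(g)\delta(y_*)\,(2\omega-\beta)(t_3)$. The discriminant of $q_p$ equals
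\[
-16\,\delta(p)\,p_{12}\,p_{21}/p_{11}^4,
\]
so its leading monomial is $\beta(t_3)^{-1}$. Since $\bG$ is adjoint, $\beta\notin2X^*(T)$, and the discriminant is not a square in $\C(T)$. Hence $q_p$ is irreducible over $\C(T)$, and so $q_p=q_{p'}$. The constant terms give $(p_{22}/p_{11})^2=(p_{22}'/p_{11}')^2$. Comparing leading coefficients in $t_3$, we get
\[
F(yt_1\tilde x\xi_1)^2=F(yt_1\tilde x'\xi_1)^2
\]
as rational functions of $t_1$.

By transversality, $\tilde x[\xi_1]=\exp(Z)[\xi_1]$ and $\tilde x'[\xi_1]=\exp(Z')[\xi_1]$, where $Z,Z'$ lie in the sum of the root spaces $\mathfrak g_{-\gamma}$ outside the Lie algebra of $\mathcal P$. Denote their coordinates by $Z_\gamma,Z_\gamma'$. Expand $F(y\exp(\Ad(t_1)Z)\xi_1)$ as a power series in the inverses of the simple roots of $t_1$, and do the same for $Z'$. The two series have equal squares and the same non-zero constant term, so they are equal. The coefficient of $\gamma(t_1)^{-1}$ is $c_\gamma Z_\gamma$ plus a polynomial in the coordinates of smaller height, and $c_\gamma\ne0$ by Definition \ref{def:generic}(1). By induction on the height, $Z=Z'$.

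Therefore $x^{-1}x'$ fixes $t_2y[\xi_1]$ for $t_2$ in general position, and hence for all $t_2\in T$. The pointwise stabilizer of the orbit $Ty[\xi_1]$ is normalized by $T$. By Definition \ref{def:generic}(2), its Lie algebra is zero. So it is finite, hence centralized by $T$, hence contained in $T$, and hence trivial.
\end{proof}

We can now describe the tests. For a formula $\psi$, write $(\Many t)\psi(t)$ for the statement that the set $S=\{t\in A\mid\psi(t)\}$ satisfies $SS^{-1}=A$. This is first order relative to $A$. It implies that $S$ is infinite, and it holds if $S$ contains all large powers of $a$. Given $s\in A$ and $y,y_*\in\Gamma$, let $\cD$ be the set of $x\in\Gamma$ such that
\[
(\Many t_1)(\Many t_2)(\Many t_3)(\Many t)\ \bigl[P(x;\bt)t\text{ and }P(x;\bt)ts\text{ are opposite in }\Gamma\bigr].
\]
For $h=(h_0,h_1,h_2,h_3)$, put
\[
V(x;h)=(h_0xh_1)\,h_2\,(h_0xh_1)^{-1}h_3 .
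\]
The word $P$ will identify the elements of $\cD$, and the word $V$ will move an arbitrary element into $\cD$.

\begin{proposition}\label{prop:tests}
For every subgroup $\Gamma'\subseteq\Gamma$ of finite index, there are $s\in A$ and $y,y_*\in\Gamma'$ with the following properties.
\begin{enumerate}
\item Let $\Lambda$ be an arithmetic group containing $a,y,y_*$. Let $x\in\cD$ and $x'\in\Lambda$. If $P(x;\bt)t\in\Gamma$ and $P(x';\bt)t\in\Lambda$ are opposite for no $(\bt,t)\in A^4$, then $x=x'$.
\item If $x\in\Gamma$, $x'\in\bG(K)$ and $x\neq x'$, then there is $h\in(\cD\cap\Gamma')^4$ such that $V(x;h)\in\cD$ and $V(x;h)\ne V(x';h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Choice of the parameters.} Since $M$ is not compact, $T_M$ has a non-compact root $\beta$. Let $\mu_0\in M^\circ$ be the image of $\left(\begin{smallmatrix}\sqrt2&1\\1&\sqrt2\end{smallmatrix}\right)$ under the corresponding homomorphism $\SU(1,1)\to M$. By Lemma \ref{lem:transverse}(2), $\mu_0\tau$ is regular for almost every $\tau\in T_M$. If $\beta(\tau)=e^{2i\theta}$, then $\mu_0\tau$ lies in the product of $T_M$ and the image of $\SU(1,1)$, and its image in $\SU(1,1)/\{\pm1\}$ has trace $\pm2\sqrt2\cos\theta$. So a regular $\mu_0\tau$ is elliptic exactly when $\mathrm{Re}\,\beta(\tau)<0$.

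Choose $s\in A$ with $\beta(m(s))$ close to $-1$. Then there is an open set $\mathcal U\subseteq T_M$, of Haar measure greater than $1/2$, such that for all $\tau\in\overline{\mathcal U}$ the elements $\mu_0\tau$ and $\mu_0\tau m(s)$ are regular and exactly one of them is elliptic. By compactness, every $\mu$ in some open neighborhood $\cO_1$ of $T_M\mu_0$ has the same property, with $\mathcal U$ replaced by a translate. Any two translates of $\mathcal U$ meet. So Lemmas \ref{lem:torus} and \ref{lem:types}(2) give
\begin{equation}\label{eq:many}
(\Many t)\,[pt\text{ and }pts\text{ are opposite}]
\end{equation}
for every transverse $p\in\Gamma$ with $m(p)\in\cO_1$.

Choose open neighborhoods $\cO$ of $T_M$ and $\cO_*$ of $\mu_0$ in $M^\circ$ such that $(\cO T_M)^3\cO_*\subseteq\cO_1$. By Lemma \ref{lem:shape}(5), there are generic $y,y_*\in\Gamma'$ with $m(y)\in\cO$ and $m(y_*)\in\cO_*$. We claim that
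\begin{equation}\label{eq:robust}
\{x\in\Gamma\cap\cB\mid m(x)\in\cO\}\subseteq\cD .
\end{equation}
Let $x$ be in the set on the left, and let $\bt=(a^{n_1},a^{n_2},a^{n_3})$. By Lemma \ref{lem:shape}(1),(3), as $\min n_i\to\infty$, the element $m(P(x;\bt))$ approaches the compact subset $m(y)T_Mm(x)T_Mm(y)T_Mm(y_*)$ of $\cO_1$. By Lemma \ref{lem:torus}, $P(x;\bt)$ is transverse if $n_1$, $n_2$ and $n_3$ are successively chosen outside finite sets. Now \eqref{eq:robust} follows from \eqref{eq:many}.

\smallskip
\emph{Proof of (1).} Let $\Sigma$ be the set of $\bt\in A^3$ such that $P(x;\bt)t$ and $P(x;\bt)ts$ are opposite for infinitely many $t\in A$. Since $x\in\cD$, Lemma \ref{lem:torus} shows that $\Sigma$ is Zariski dense in $T^3$. It remains dense after we discard the $\bt$ for which $p=P(x;\bt)$ or $p'=P(x';\bt)$ is not transverse. For each remaining $\bt$, Lemma \ref{lem:wall} applies to $p$ and $p'$, with either $a$ or $a^{-1}$. By Lemma \ref{lem:rigid}, $x=x'$.

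\smallskip
\emph{Proof of (2).} The reflection $s_\alpha$ fixes the roots of $L$, so conjugation by $w$ induces an automorphism of $M$ that is trivial on $T_M$. Such an automorphism is conjugation by an element of $T_M$. Hence there is $t_0\in T(K\otimes\R)^\circ$ such that
\[
m(w^{-1}lw)=m(t_0)^{-1}m(l)m(t_0)\qquad(l\in L).
\]
Choose $b$ in the image of $\SL_2(\R)$ so that $b$, $bw$ and $w^{-1}b$ all come from the big cell of $\SL_2(\R)$. These three elements lie in $\cB$, and $m$ is trivial on them.

The element $z=x^{-1}x'\neq1$ acts non-trivially on the flag variety $G/LU$, so its fixed set is nowhere dense. Choose $x_1\in G^\circ\cap\cB$ with $m(x_1)\in\cO$ such that $z$ does not fix $x_1LU$. Then choose $y_0\in G^\circ\cap\cB$ with $m(y_0)\in\cO$ and $y_0xx_1\in\cB$. Put $l=\lambda(y_0xx_1)$.

By Lemma \ref{lem:shape}(4), there are sequences $h_0,h_1,h_2,h_3$ in $\Gamma'$ of shapes
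\[
(1,y_0),\qquad(x_1,1),\qquad(t_0,b),\qquad(b,1).
\]
By Lemma \ref{lem:shape}(3) and \eqref{eq:robust}, they eventually lie in $\cD$. By Lemma \ref{lem:shape}(1),(2), the sequence $h_0xh_1$ has shape $(l,1)$ and its inverse has shape $(w,w^{-1}l^{-1})$. So $V(x;h)$ has shape
\[
\bigl(l\,t_0\,\lambda(bw)\,(w^{-1}l^{-1}w)\,\lambda(w^{-1}b),\ 1\bigr).
\]
Hence $m(V(x;h))$ tends to $m(l)m(t_0)m(w^{-1}l^{-1}w)=m(t_0)\in T_M$. By \eqref{eq:robust}, $V(x;h)$ eventually lies in $\cD$.

Finally, $V(x;h)=V(x';h)$ holds only if $z$ commutes with $j=h_1h_2h_1^{-1}$. The sequence $j$ has a shape whose first entry is $x_1t_0\lambda(bw)\in x_1L$. So $j\xi\to x_1LU$ for all $\xi$ in a dense open subset of $G/LU$. Choose $\xi$ such that both $\xi$ and $z\xi$ are in this subset. If $z$ commuted with infinitely many terms of $j$, it would fix $x_1LU$. So $V(x;h)\neq V(x';h)$ eventually.
\end{proof}

\section{Proof of Theorem \ref{thm:main.bi}}\label{sec:proof}
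\makeatletter
\def\@currentlabel{\ref{thm:main}}\label{thm:main.bi}
\makeatother

We verify the hypothesis of Lemma \ref{lem:logic} for all the codes of groups in $\cC$. In this section, ``uniformly'' means that the formula depends neither on $\Gamma$ nor on any other choice. By Lemma \ref{lem:torus}, the groups $A_T$ are uniformly definable: they consist of the twelfth powers in a centralizer.

\begin{claim}\label{claim:comm}
For $T$ admissible and $g\in T(K)$, the set $\{(x,x')\in\Gamma^2\mid x'=gxg^{-1}\}$ is uniformly definable.
\end{claim}

\begin{proof}
Put $\Lambda=g^{-1}\Gamma g$. This is an arithmetic group, and it contains $A_T$. Apply Proposition \ref{prop:tests} with $A=A_T$ and $\Gamma'=\Gamma\cap\Lambda$. The elements $gyg^{-1}$ and $gy_*g^{-1}$ lie in $\Gamma$, so we may use them as parameters. Let $P'$ be the word $P$ with these elements in place of $y$ and $y_*$. Since $g$ commutes with $A$,
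\[
P'(x';\bt)t=g\,P(g^{-1}x'g;\bt)t\,g^{-1}.
\]
This element lies in $X^\pm(\Gamma)$ if and only if $P(g^{-1}x'g;\bt)t\in X^\pm(\Lambda)$.

Let $R_1(x,x')$ say that $x\in\cD$ and that $P(x;\bt)t$ and $P'(x';\bt)t$ are opposite in $\Gamma$ for no $(\bt,t)\in A^4$. No element is opposite to itself, so Proposition \ref{prop:tests}(1) shows that $R_1(x,x')$ holds exactly when $x\in\cD$ and $x'=gxg^{-1}$.

Let $R(x,x')$ say that, for all $h,h'\in\Gamma^4$,
\[
\Bigl(\bigwedge_{i=0}^3R_1(h_i,h_i')\ \wedge\ V(x;h)\in\cD\Bigr)\ \longrightarrow\ R_1\bigl(V(x;h),V(x';h')\bigr).
\]
This holds if $x'=gxg^{-1}$. Otherwise it fails, by Proposition \ref{prop:tests}(2) applied to $x$ and $g^{-1}x'g$.
\end{proof}

We now pass to congruence subgroups. Some care is needed, since $\Gamma$ need not be a congruence subgroup itself. Choose $n\geq1$ such that $x^n\in\Gamma$ for all $x\in\bG(O)$. Choose a normal subgroup $\Gamma^+\subseteq\Gamma$ of finite index that is contained in $\bG(O)$. For a prime $\fp$ of $O$, let $\ell$ be its residue characteristic, let $\F_\fp$ be its residue field, and let $G_j$ be the $j$-th congruence subgroup of $\bG(O_\fp)$. Call $\fp$ \emph{good} if it has the following properties.
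\begin{itemize}
\item The prime $\ell$ is unramified in $K$, exceeds $d$, and does not divide $n$. The group $\bG$ has good reduction at $\fp$ and is isotropic over $K_\fp$, and $\Gamma\subseteq\bG(O_\fp)$.
\item The subgroup $S_\fp\subseteq\bG(\F_\fp)$ generated by the unipotent elements is simple and has trivial centralizer. The closure of $\Gamma^+$ in $\bG(O_\fp)$ contains the full preimage of $S_\fp$.
\item For $j\geq1$, the exponential map identifies $\ell^j\mathfrak g(O_\fp)$ with $G_j$, and $\mathfrak g(\F_\fp)$ with $G_j/G_{j+1}$. The latter group has no non-trivial proper $S_\fp$-invariant subgroup.
\end{itemize}
These are standard consequences of good reduction and strong approximation \cite{PlR}, and they hold for all but finitely many $\fp$. Put $\Gamma(\fp)=\Gamma\cap G_1$.

\begin{claim}\label{claim:cong}
The subgroups $\Gamma(\fp)$, for good $\fp$, are uniformly definable.
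\end{claim}

\begin{proof}
By Theorem \ref{thm:known}(2), there is an admissible $T$ which is isotropic over $K_\fp$. By Theorem \ref{thm:known}(1), there is $g\in T(K)$ which is integral at every prime other than $\fp$ and generates an unbounded subgroup of $T(K_\fp)$. Consider the open subgroup
\[
H=\{x\in\bG(O_\fp)\mid gxg^{-1}\in\bG(O_\fp)\}.
\]
The group $G_1$ spans the algebra of $d\times d$ matrices over $K_\fp$. So, after replacing $g$ by a power, we may assume that $G_1\not\subseteq H$. Let $k\ge2$ be minimal with $G_k\subseteq H$.

Choose $Z\in\mathfrak g(O_\fp)$ which is tangent to $T$ and is non-zero modulo $\fp$. The element $\exp(\ell^{k-1}Z)$ commutes with $g$, so it lies in $H$. Choose $t\in\Gamma^+$ congruent to it modulo $G_k$. Then $t\in H\cap G_{k-1}$ and $t\notin G_k$. By Claim \ref{claim:comm}, the set
\[
Y=\{\gamma\in\Gamma\mid g\gamma t^n\gamma^{-1}g^{-1}\in\Gamma\}
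\]
is uniformly definable, with $t^n$ as an additional parameter.

We claim that $\gamma\in Y$ if and only if $u=\gamma t\gamma^{-1}$ lies in $H$. If $u\in H$, then $gug^{-1}\in\bG(O)$, so its $n$-th power is in $\Gamma$. Conversely, if $\gamma\in Y$, then $u^n\in H$. Since $u$ has order $\ell$ modulo $G_k$ and $\ell\nmid n$, we get $u\in H$.

It follows that $1\in Y$. As $[G_1,G_{k-1}]\subseteq G_k$, the set $Y$ is a union of cosets of $\Gamma(\fp)$. The $S_\fp$-conjugates of $t$ generate $G_{k-1}/G_k$, and $G_{k-1}\not\subseteq H$. So the image of $Y$ modulo $\fp$ does not contain $S_\fp$. Now
\[
N=\{x\in\Gamma\mid(\forall\gamma,\gamma'\in\Gamma)\ \gamma x\gamma'\in Y\leftrightarrow\gamma\gamma'\in Y\}
\]
is a normal subgroup with $\Gamma(\fp)\subseteq N\subseteq Y$. Its image modulo $\fp$ is normalized by $S_\fp$ and does not contain $S_\fp$, so it is trivial. Thus $N=\Gamma(\fp)$.
\end{proof}

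From now on, fix one admissible torus $T$.

\begin{claim}\label{claim:ring}
There is $1\neq a\in A_T$ such that $\langle a\rangle$ and the operation $(a^i,a^j)\mapsto a^{ij}$ are uniformly definable.
\end{claim}

\begin{proof}
Let $\mathcal N$ be the family of all normal subgroups of $\Gamma$ that the formula of Claim \ref{claim:cong} defines, as its parameters vary. We can quantify over $\mathcal N$, and it contains $\Gamma(\fp)$ for all good $\fp$. For $t,z\in A_T$, write $t\preceq z$ if
\[
(\forall N\in\mathcal N)(\forall\gamma\in\Gamma)\quad[\gamma,t]\in N\ \longrightarrow\ [\gamma,z]\in N .
\]
If $z\in\langle t\rangle$, then $t\preceq z$, whatever else $\mathcal N$ contains.

Let $a_0$ generate $A_T$. We show the converse for $t=a_0^i$ with $|i|$ large. Suppose that $z=a_0^j$ and $i\nmid j$. The number $\alpha(a_0)$ is a unit of infinite order in the splitting field of $T$. By Theorem \ref{thm:known}(4), it has order exactly $|i|$ modulo some prime of that field. The norm of this prime exceeds $|i|$. So, for $|i|$ large, it lies over a good prime $\fp$ at which $T$ has good reduction. The reductions of $t$ and $z$ satisfy $\alpha(\bar t)=1\ne\alpha(\bar z)$.

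Let $\mathfrak h$ be the Lie algebra of the derived group of the connected centralizer of $\bar t$. It has $\alpha$ as a root, so $\bar z$ acts non-trivially on it. This derived group is quasi-split over $\F_\fp$, so $\mathfrak h$ is generated by nilpotent elements defined over $\F_\fp$. One of them is not fixed by $\bar z$. Its exponential is an element of $S_\fp$ that commutes with $\bar t$ but not with $\bar z$. This element lifts to $\Gamma$, so $t\not\preceq z$.

Take $a=a_0^{i_0}$ with $i_0$ large. Then $\langle a\rangle=\{z\in A_T\mid a\preceq z\}$. For $i\ne0$, we have $a^i\preceq a^j$ if and only if $i\mid j$. So addition, divisibility and the constant $1$ are uniformly definable on the exponents. As J.~Robinson \cite{Rob} observed, they define multiplication. Explicitly, $j=i^2$ if and only if $j+i$ is a least common multiple of $i$ and $i+1$, and $j-i$ is a least common multiple of $i$ and $i-1$.
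\end{proof}

Let $e$ be a code of $\Gamma$, and write $\gamma_k=\gamma_{e,k}$. Identify $A=\langle a\rangle$ with the ring $\Z$ by Claim \ref{claim:ring}.

\begin{claim}\label{claim:code}
The relation $x=\gamma_k$ between $x\in\Gamma$ and $k\in\N\subseteq A$ is uniformly definable.
\end{claim}

\begin{proof}
Apply Proposition \ref{prop:tests} to this $A$, with $\Gamma'=\Gamma$. The groups $\Gamma_e$ are uniformly interpreted in $\Z$. So the two relations
\[
P(\gamma_k;a^{n_1},a^{n_2},a^{n_3})\,a^{n_4}\in X^\pm(\Gamma)
\]
on the integers $k,n_1,\dots,n_4$ are defined by fixed formulas of arithmetic. Their parameters are $e$ and indices of $a,y,y_*$. Therefore the following statement $C_1(x,k)$ is uniformly definable in $\Gamma$: the element $x$ lies in $\cD$, and $P(x;\bt)t$ and $P(\gamma_k;\bt)t$ are opposite for no $(\bt,t)\in A^4$. By Proposition \ref{prop:tests}(1) with $\Lambda=\Gamma$, it holds exactly when $x\in\cD$ and $x=\gamma_k$.

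An index $k'$ of $V(\gamma_k;\gamma_{k_0},\dots,\gamma_{k_3})$ is computable from $e,k,k_0,\dots,k_3$. Let $C(x,k)$ say that, for all $h\in\Gamma^4$ and all $k_0,\dots,k_3$,
\[
\Bigl(\bigwedge_{i=0}^3C_1(h_i,k_i)\ \wedge\ V(x;h)\in\cD\Bigr)\ \longrightarrow\ C_1\bigl(V(x;h),k'\bigr).
\]
By Proposition \ref{prop:tests}(2), $C(x,k)$ holds exactly when $x=\gamma_k$.
\end{proof}

Claims \ref{claim:ring} and \ref{claim:code} give the hypothesis of Lemma \ref{lem:logic}, and part (1) of that lemma proves Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollaries \ref{cor:sentence} and \ref{cor:more}]
Arithmetic groups are finitely generated, so every group in $\cC$ has a code. Let $E$ be the set of codes that describe a group as in item 1 of the Notation section, with $\bG=\Aut(\mathfrak g)^\circ$. The conditions on $K$, on $\mathfrak g$ and its real forms, and on the generators lying in $G^\circ$ are decidable, by Tarski's theorem. Commensurability with $\bG(O)$ says that each of two recursively enumerable matrix groups is covered by finitely many cosets of their intersection. This can be expressed in arithmetic. So $E$ is definable in $\Z$, and Lemma \ref{lem:logic}(2) gives Corollary \ref{cor:sentence}.

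The subclasses in Corollary \ref{cor:more} correspond to definable subsets of $E$. Indeed, a lattice is uniform exactly when it has no non-trivial unipotent element, the real forms can be computed from the code, and a single code forms a definable set. Finally, membership of $\gamma_{e,k}$ in the subgroup generated by a coded finite tuple is a recursively enumerable relation. So the last assertion follows from Claim \ref{claim:code}.
\end{proof}

\end{document}
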